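\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}

\begin{document}

\title{Neighborly discs and real K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surface in $\R^N$ is {\em $k$-neighborly} if any $k$ of its points form its full intersection with a supporting hyperplane. Perles asked for the least $N$ for which such a surface exists. For every $k$ we construct a $k$-neighborly disc in $\R^{4k-1}$ that keeps this property under small perturbations. This is the least possible dimension whenever $k$ is a power of two, and for any $k$ it exceeds the least one by at most $\log_2 k$.

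The same construction gives a $4k$-dimensional space of real functions on the plane that interpolates at any $2k+1$ points. This solves Borsuk's problem on $m$-regular maps of the plane for all $m=2^r+1$. The functions are sections of the product of two complex conjugate line bundles on a real K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Neighborly embeddings and the problem of Perles}
An embedding $f: M \to \R^N$ of a manifold is called {\em $k$-neighborly} if, for any set $Z \subset M$ of $k$ points, some affine function on $\R^N$ is zero on $f(Z)$ and positive on $f(M \setminus Z)$. Denote by $d(k,n)$ the least $N$ such that some $n$-dimensional manifold has a $k$-neighborly embedding in $\R^N$. The property is inherited by open subsets, so it is enough to consider balls. The problem of finding $d(k,n)$ was posed by M.~Perles in 1982, see \cite{KW}.

\begin{example} \rm
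\label{ex}
The curve $t \mapsto (t, t^2, \dots, t^{2k})$ is $k$-neighborly: the required functions are $\prod (t-t_i)^2$. This is optimal, and $d(k,1)=2k$. In the plane $\C$ one can use the functions $\prod |z-z_i|^2$ in the same way. They lie in the space of real-valued polynomials of degree at most $k$ in each of $z$ and $\bar z$, therefore $d(k,2) \leq k^2+2k$.
\end{example}

Kalai and Wigderson \cite{KW} proved the estimate $d(k,n) \leq 2k(k-1)n$ for $k \geq 2$. Vassiliev \cite{Vn} considered the embeddings that remain $k$-neighborly under small perturbations, and used Stiefel--Whitney classes of configuration spaces to estimate their ambient dimension from below.

\subsection{Regular maps of the plane}
A continuous map $\R^2 \to \R^N$ is {\em $m$-regular} if the images of any $m$ distinct points are linearly independent. Equivalently, the linear combinations of its components interpolate arbitrary data at any $m$ points. Let $I(m)$ be the least $N$ for which such a map exists; the question about this number goes back to Borsuk \cite{Bo}. Let $\alpha(m)$ be the sum of the binary digits of $m$. Then
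\begin{equation}
\label{CH}
2m - \alpha(m) \leq I(m) \leq 2m-1 .
\end{equation}
The left inequality is a theorem of Cohen and Handel \cite{CH}, see also \cite{Vi}. The right one is provided by the harmonic polynomials of degree less than $m$. The general construction of \cite{BJJM}, based on punctual Hilbert schemes, also gives $2m-1$ for the plane. The two sides of (\ref{CH}) agree only if $m$ is a power of two.

\subsection{Main results}

\subsubsection{Neighborly surfaces}
Let $D \subset \R^2$ be the closed unit disc.

\begin{theorem}
\label{main}
For any natural $k$,

1$)$ there is a polynomial map $D \to \R^{4k-1}$ such that this map and all maps sufficiently close to it in the $C^{2k}$-topology are $k$-neighborly embeddings with everywhere injective differential;

2$)$ $4k - \alpha(k) \leq d(k,2) \leq 4k-1$.

\noindent
In particular, $d(k,2)=4k-1$ if $k$ is a power of two.
\end{theorem}

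The lower estimate is a simple consequence of (\ref{CH}) and holds for all topological embeddings; what is new here is the construction. So, if $k$ is a power of two, the topological, smooth and stable versions of the problem all have the same answer.

\begin{corollary}
\label{sphere}
The sphere $S^2$ has a $k$-neighborly topological embedding in $\R^{4k}$.
\end{corollary}

\subsubsection{Interpolation and moments}

\begin{theorem}
\label{reg}
$I(m) \leq 2m-2$ for every odd $m \geq 3$. In particular, $I(2^r+1) = 2^{r+1}$ for all $r \geq 1$.
\end{theorem}

\begin{corollary}
\label{meas}
For any compact set $K \subset \R^2$ there are $4k$ real polynomials whose integrals distinguish each non-negative measure supported at $\leq k$ points of $K$ from all other finite non-negative measures on $K$. If $K$ has interior points and $k$ is a power of two, then no $4k-1$ real continuous functions have this property.
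\end{corollary}

\subsubsection{Functionals of finite index}
All these statements have a common origin. By a {\em functional} we mean a continuous linear map $\lambda: C^{2k}(D,\R) \to \R$, and we extend it $\C$-linearly to $C^{2k}(D,\C)$.

\begin{definition} \rm
The {\em index} of a functional $\lambda$ is the supremum of the dimensions of the complex subspaces of $C^{2k}(D,\C)$ on which the Hermitian form $B_\lambda(u,v)=\lambda(u \bar v)$ is negative definite. A subspace $\LL \subset C^{2k}(D,\R)$ is {\em $k$-detecting} if no non-zero functional of index $\leq k$ vanishes on it.
\end{definition}

For instance, the index of a linear combination of evaluations at distinct points is the number of its negative coefficients.

\begin{theorem}
\label{detect}
For any natural $k$ there is a $k$-detecting subspace of dimension $4k$ that contains the constants.
\end{theorem}

Theorems \ref{main}, \ref{reg} and Corollaries \ref{sphere}, \ref{meas} are deduced from Theorem \ref{detect} in \S~\ref{func}. Theorem \ref{detect} is proved in \S~\ref{final}, after the preparations in \S\S~\ref{k3}, \ref{inters}.

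\subsection{Hermitian squares and conjugate curves}
As in Example \ref{ex}, we take a space $W$ of complex functions of dimension $k+1$, and a space $\LL$ that contains $|g|^2$ for all $g \in W$. A functional of index $\leq k$ that vanishes on $\LL$ is then concentrated on the real zeros of some non-zero $g \in W$. These zeros lie in the intersection of the complex curve $\{g=0\}$ with the conjugate curve. On a suitable K3 surface we can take $\dim \LL = 4k$, and each of these intersections carries only one linear relation, which involves all its points. It remains to find a real disc that does not contain any such intersection entirely.

Several ingredients of this argument are known. K3 surfaces of degree $\geq 4m-4$ with Picard group generated by the polarization have embeddings in which any $m$ complex points are independent \cite{Kn}; for $m=2k+1$ this requires $4k+2$ functions. Cayley--Bacharach relations were applied to functionals on squares by Blekherman \cite{Bl}. Shrinking the domain until only the schemes concentrated at one point matter is the method of \cite{BJJM}. The construction of real K3 surfaces from involutions of lattices follows Nikulin \cite{Ni}.

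\medskip
The subscript of a sign $\Box$ is the number of the statement whose proof has just been completed.

\section{Admissible functionals. Proof of Theorems \ref{main}, \ref{reg} and their corollaries}
\label{func}

\subsection{Main definition}
For a set $Z=\{z_1, \dots, z_k\}$ of $k$ points of $D$, put
$$Q_Z(x) = |x-z_1|^2 \cdot \ldots \cdot |x-z_k|^2 ,$$
and let $J_Z \subset C^{2k}(D,\R)$ be the space of functions that vanish on $Z$ together with their first derivatives. It is a closed subspace of codimension $3k$.

\begin{definition} \rm
A functional is {\em admissible} if, for some $k$-point set $Z$, it is non-negative on all non-negative functions from $J_Z$. A finite-dimensional subspace $\LL \subset C^{2k}(D,\R)$ is {\em $k$-supporting} if no non-zero admissible functional vanishes on it.
\end{definition}

If a complex function $v$ vanishes on $Z$, then $|v|^2 \in J_Z$. So, for admissible $\lambda$, the form $B_\lambda$ is non-negative on a subspace of codimension $k$, and the index of $\lambda$ is at most $k$.

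\begin{lemma}
\label{supp}
Let $\LL$ be $k$-supporting. Then

1$)$ $\LL$ interpolates arbitrary values at any $2k+1$ points of $D$;

2$)$ $\LL$ interpolates arbitrary $1$-jets at any $k$ points of $D$;

3$)$ for any $k$-point set $Z$ there are $F \in \LL \cap J_Z$ and $c>0$ such that $F \geq c\, Q_Z$ on $D$.
\end{lemma}

\noindent
{\it Proof.} 1) Otherwise a non-zero combination of evaluations at $2k+1$ points vanishes on $\LL$. After a change of sign, at most $k$ of its coefficients are negative. Then it is admissible: take any $Z$ containing the corresponding points.

2) Any functional that depends only on the $1$-jets at the points of $Z$ is zero on $J_Z$, and hence is admissible.

3) By the Taylor formula, the supremum of $|u|/Q_Z$ over $D \setminus Z$ is a continuous norm on $J_Z$. Therefore the convex cone
$$\Pi = \{u \in J_Z : u \geq c\,Q_Z \mbox{ for some } c>0\}$$
is open in $J_Z$; it contains $Q_Z$. Suppose that $\Pi \cap \LL = \emptyset$. By the Hahn--Banach theorem, there is a continuous linear function $\lambda$ on $J_Z$ that is positive on $\Pi$ and zero on $\LL \cap J_Z$. Extend it linearly to $C^{2k}(D,\R)$ so that it vanishes on $\LL$. The extension is continuous, because $J_Z$ is closed and has finite codimension. If $u \in J_Z$ is non-negative, then $u + \varepsilon Q_Z \in \Pi$ for all $\varepsilon>0$, and so $\lambda(u) \geq 0$. Thus $\lambda$ is a non-zero admissible functional vanishing on $\LL$, a contradiction. \hfill $\Box_{\ref{supp}}$

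\subsection{Collisions of points and stability}
The constant in the next estimate remains the same when the points of $Z$ approach one another.

\begin{lemma}
\label{norm}
There is a constant $C$, depending only on $k$, such that every admissible functional satisfies
\begin{equation}
\label{est}
\|\lambda\| \leq C \max_{i+j \leq 2k} |\lambda(x_1^i x_2^j)| .
\end{equation}
\end{lemma}

\noindent
{\it Proof.} We use the Kergin interpolation formula in the form given in \cite{Mi}. For points $p_0, \dots, p_r \in D$, let $\int_{[p_0, \dots, p_r]} \psi$ be the integral of $\psi(\sum t_i p_i)\, dt_1 \dots dt_r$ over the simplex $\{t_i \geq 0, \ t_0 + \dots + t_r =1\}$; for $r=0$ it is $\psi(p_0)$. The Newton--Leibniz formula gives
$$\int_{[p_1, \dots, p_r, x]} \psi - \int_{[p_1, \dots, p_r, y]} \psi = \int_{[p_1, \dots, p_r, y, x]} \partial_{x-y} \psi ,$$
where $\partial_\xi$ is the derivative along a constant vector $\xi$. Let $y_1, \dots, y_{2k}$ be the sequence $z_1, z_1, \dots, z_k, z_k$. Applying the identity $2k$ times, we represent any $u \in C^{2k}(D,\R)$ as $P+R$, where
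$$P(x) = \sum_{r=0}^{2k-1} \int_{[y_1, \dots, y_{r+1}]} \partial_{x-y_1} \dots \partial_{x-y_r} u ,$$
$$R(x) = \int_{[y_1, \dots, y_{2k}, x]} \partial_{x-y_1} \dots \partial_{x-y_{2k}} u .$$
Let $\|u\|_{C^{2k}} \leq 1$. Then $P$ is a polynomial of degree $<2k$ with coefficients bounded by a constant $C_1 = C_1(k)$, and $|R| \leq C_1 Q_Z$ on $D$. The last inequality implies that $R \in J_Z$. The functions $C_1 Q_Z \pm R \in J_Z$ are non-negative, so $|\lambda(R)| \leq C_1 \lambda(Q_Z)$. Hence $|\lambda(u)| \leq |\lambda(P)| + C_1 \lambda(Q_Z)$. It remains to note that $Q_Z$ is a polynomial of degree $2k$ whose coefficients are bounded uniformly in $Z$. \hfill $\Box_{\ref{norm}}$

\begin{proposition}
\label{stab}
Suppose that functions $f_1, \dots, f_N$ span a $k$-detecting space. Then any $N$ functions sufficiently close to them in $C^{2k}(D,\R)$ span a $k$-supporting space.
\end{proposition}

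\noindent
{\it Proof.} Otherwise there are sequences $f_{i,n} \to f_i$ and non-zero admissible functionals $\lambda_n$ with $\lambda_n(f_{i,n})=0$ for all $i$. Normalize $\lambda_n$ so that the maximum in (\ref{est}) equals $1$. By Lemma \ref{norm}, the norms $\|\lambda_n\|$ are bounded. The space $C^{2k}(D,\R)$ is separable, so we can assume that $\lambda_n$ converges weak-$*$ to a functional $\lambda$. For it, the maximum in (\ref{est}) is also $1$, hence $\lambda \neq 0$. Further,
$$\lambda(f_i) = \lim \lambda_n(f_i - f_{i,n}) = 0 .$$
If $B_\lambda$ were negative definite on a $(k+1)$-dimensional subspace, then so would be $B_{\lambda_n}$ for large $n$. Therefore the index of $\lambda$ is at most $k$, which contradicts the assumption. \hfill $\Box_{\ref{stab}}$

\subsection{Proof of Theorems \ref{main} and \ref{reg}}
\label{prmain}
Take a basis of the space from Theorem \ref{detect} that includes the function $1$, and approximate its other elements in the $C^{2k}$-norm by polynomials. By Proposition \ref{stab}, we obtain a polynomial map $f : D \to \R^{4k-1}$ such that the components of $(1,f)$ span a $k$-supporting space $\LL$, and the same is true for all maps close to $f$. By the three statements of Lemma \ref{supp}, each of these maps is injective, has injective differential, and is $k$-neighborly. This proves statement 1 of Theorem \ref{main} and the upper estimate in statement 2.

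By Lemma \ref{supp}(1), the map $(1,f)$ to $\R^{4k}$ is $(2k+1)$-regular on the interior of $D$, which is homeomorphic to $\R^2$. Thus $I(2k+1) \leq 4k$. For $2k+1 = 2^r+1$ the opposite inequality is given by (\ref{CH}). \hfill $\Box_{\ref{reg}}$

\medskip
Now let $g: \R^2 \to \R^N$ be any $k$-neighborly topological embedding. We claim that $(1,g)$ is $(2k+1)$-regular. Suppose that $\sum c_i (1, g(p_i))=0$ is a nontrivial relation for $2k+1$ distinct points. Its coefficients sum to zero, so both signs occur among them, and we can assume that at most $k$ are negative. Choose a $k$-point set $Z$ that contains all $p_i$ with $c_i<0$ and no $p_i$ with $c_i>0$. The affine function $\ell$ corresponding to $Z$ satisfies $\sum c_i \ell(g(p_i))>0$, which contradicts the relation. Hence, by (\ref{CH}),
$$N+1 \geq 4k+2 - \alpha(2k+1) = 4k+1-\alpha(k).$$
\hfill $\Box_{\ref{main}}$

\subsection{Proof of Corollaries \ref{sphere} and \ref{meas}}
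Let $f$ and $\LL$ be as in \S~\ref{prmain}, and put $\rho(x) = 1-|x|^2$. The map $(\rho, \rho f) : D \to \R^{4k}$ defines an embedding of the sphere $D/\partial D$. The affine functions on $\R^{4k}$ correspond to the functions $c + \rho F$ with $c \in \R$ and $F \in \LL$.

Let $Z$ consist of $k$ interior points of $D$. Take $F$ from Lemma \ref{supp}(3), and take $G \in \LL$ with the same $1$-jets on $Z$ as $1/\rho$. The ratio $(1/\rho - G)/Q_Z$ is bounded near $Z$ and tends to $+\infty$ at $\partial D$, so it is bounded from below. For small $\varepsilon>0$, the function $\varepsilon + \rho(F - \varepsilon G)$ is therefore zero on $Z$ and positive on the rest of $D$. If $Z$ consists of the point $\partial D/\partial D$ and a set $Z'$ of $k-1$ interior points, take $\rho(F_1+F_2)$, where $F_1$ and $F_2$ are given by Lemma \ref{supp}(3) for two different $k$-point sets containing $Z'$. \hfill $\Box_{\ref{sphere}}$

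\medskip
In Corollary \ref{meas} we can assume that $K \subset D$. If $\mu$ and $\nu$ are different finite non-negative measures and $\nu$ is supported at $\leq k$ points, then $\mu-\nu$ is a non-zero admissible functional, so it does not vanish on $\LL$. Conversely, any collection of functions with the stated property is $(2k+1)$-regular on a disc in $K$. Indeed, the positive and the negative parts of a nontrivial relation for $2k+1$ points are different measures with equal integrals, and one of them is supported at $\leq k$ points. It remains to apply (\ref{CH}). \hfill $\Box_{\ref{meas}}$

\section{A real K3 surface with two conjugate linear systems}
\label{k3}

\subsection{Facts on K3 surfaces}
A K3 surface $X$ is simply connected and has a nowhere vanishing holomorphic $2$-form $\Omega$. The lattice $H^2(X,\Z)$ is isometric to
$$\Lambda = U_1 \oplus U_2 \oplus U_3 \oplus E_8(-1) \oplus E_8(-1),$$
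where $U_i$ has a basis $e_i, e'_i$ with $e_i^2 = (e'_i)^2=0$ and $e_i \cdot e'_i=1$. A choice of such an isometry is called a {\em marking}. The Picard group $\mathrm{Pic}\, X$ consists of the integer classes orthogonal to $H^{2,0}(X)$, and the Euler characteristic of a line bundle of class $c$ is $c^2/2+2$. We need the following three theorems, see Chapters 7, 8 and 15 of \cite{Hu}.

\begin{itemize}
\item[(A)] If $\omega \in \Lambda \otimes \C$ satisfies $\omega^2=0$ and $\omega \cdot \bar\omega>0$, then there is a marked K3 surface $X$ with $H^{2,0}(X) = \C \omega$.
\item[(B)] Let $h \in \mathrm{Pic}\, X$ have positive square and be orthogonal to no class of square $-2$ in $\mathrm{Pic}\, X$. Then there is a product $w$ of reflections in such classes for which $w(h)$ or $-w(h)$ is ample.
\item[(C)] An isometry $H^2(X',\Z) \to H^2(X,\Z)$ that takes $H^{2,0}(X')$ to $H^{2,0}(X)$ and some K\"ahler class to a K\"ahler class is induced by a unique isomorphism $X \to X'$.
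\end{itemize}

\subsection{Construction of the surface}

\begin{proposition}
\label{surf}
For any natural $k$ there are a K3 surface $X$ and an antiholomorphic involution $\tau$ of $X$ such that

1$)$ $\mathrm{Pic}\, X = \Z a \oplus \Z b$, where $a^2=b^2=2k-2$ and $a \cdot b = 2k$;

2$)$ the class $h=a+b$ is ample;

3$)$ $\tau^* a = -b$;

4$)$ the set $X_\R$ of fixed points of $\tau$ is not empty.
\end{proposition}

\noindent
{\it Proof.} Let $\sigma$ be the involution of $\Lambda$ that exchanges $e_1$ with $e_2$ and $e'_1$ with $e'_2$, and acts as $-1$ on the other three summands. Put
$$a = e_3 + k e'_3 + (e_1 - e'_1), \qquad b = e_3 + k e'_3 - (e_2 - e'_2).$$
These vectors have the required products, and $\sigma a = -b$. The lattice $S = \Z a \oplus \Z b$ is primitive, because the coefficients of $sa+tb$ at $e_1$ and $e_2$ are $s$ and $-t$. Also,
\begin{equation}
\label{deg}
h \cdot a = h \cdot b = 4k-2, \qquad h^2 = 8k-4, \qquad (a-b)^2=-4 .
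\end{equation}

The orthogonal complement $T$ of $S$ in $\Lambda \otimes \R$ splits into the eigenspaces $T_+$ and $T_-$ of $\sigma$. The invariant part of $\Lambda \otimes \R$ is a plane containing $a-b$, and $T_+$ is the line spanned by the vector $p = e_1+e'_1+e_2+e'_2$ of square $4$. The anti-invariant part has signature $(2,18)$ and contains $h$, so $T_-$ has signature $(1,18)$. Choose $q \in T_-$ with $q^2=4$ outside the countably many rational hyperplanes of $T_-$, and put $\omega = p + i q$. Then $\omega^2=0$, $\omega \cdot \bar\omega = 8$, and the $\C$-linear extension of $\sigma$ takes $\bar\omega$ to $\omega$. An integer vector orthogonal to $\omega$ is orthogonal to the whole of $T$, and hence belongs to $S$.

By (A), there is a marked K3 surface $X$ with $H^{2,0}(X)=\C\omega$ and $\mathrm{Pic}\, X = S$. By (\ref{deg}), the elements of $S$ orthogonal to $h$ are the multiples of $a-b$, and none of them has square $-2$. The isometries $\pm w$ from (B) preserve $S$ and the line $\C\omega$. So we can change the marking in such a way that $h$ becomes ample.

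Let $\bar X$ be the same manifold with the opposite complex structure. It has the same intersection form, $H^{2,0}(\bar X) = \C \bar\omega$, and $-h$ is a K\"ahler class on it. Since $\sigma(-h)=h$, by (C) there is an isomorphism $\tau : X \to \bar X$ with $\tau^*=\sigma$. We regard it as an antiholomorphic map of $X$ to itself. Its square is holomorphic and acts trivially on $H^2(X,\Z)$, so it is the identity by the uniqueness in (C). Finally, the Lefschetz number of $\tau$ is $2 + \mathrm{tr}\, \sigma = -16$, therefore $\tau$ has fixed points. \hfill $\Box_{\ref{surf}}$

\medskip
Near any point of $X_\R$ there are holomorphic coordinates in which $\tau$ is the complex conjugation and $X_\R$ is $\R^2 \subset \C^2$. In particular, no non-empty open subset of $X_\R$ lies in a proper algebraic subset of $X$.

\subsection{The spaces $W$ and $V$}

\begin{lemma}
\label{irr}
Let $A$ be the line bundle of class $a$ or $b$. Then every non-zero section of $A$ has a reduced irreducible zero divisor, $H^1(X,A)=0$, and $\dim H^0(X,A)=k+1$.
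\end{lemma}

\noindent
{\it Proof.} By (\ref{deg}), the degree of any curve on $X$ with respect to $h$ is a positive multiple of $4k-2$. The zero divisors of sections of $A$ have degree exactly $4k-2$, so they are reduced and irreducible. The bundle $A^{-1}$ has negative degree, hence $H^2(X,A) \simeq H^0(X,A^{-1})^*=0$. Since $\chi(A)=k+1>0$, the bundle $A$ has a non-zero section; let $C$ be its divisor. We have $H^0(C,\OO_C)=\C$ and $H^1(X,\OO_X)=0$, so the exact sequence $0 \to A^{-1} \to \OO_X \to \OO_C \to 0$ gives $H^1(X,A^{-1})=0$. By Serre duality $H^1(X,A)=0$, and then $\dim H^0(X,A)=\chi(A)$. \hfill $\Box_{\ref{irr}}$

\medskip
Fix a curve $C_0$ of class $a$. The involution $\tau$ preserves the orientation of $X$ and reverses the orientations of curves, so $\tau C_0$ is a curve of class $-\tau^* a = b$. Put
$$A = \OO(C_0), \qquad \bar A = \OO(\tau C_0), \qquad H = A \otimes \bar A,$$
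and regard the sections of these bundles as meromorphic functions on $X$. Define
$$W = H^0(X,A), \qquad V = H^0(X,H).$$
Then $\dim W = k+1$. By the Kodaira vanishing theorem and (\ref{deg}),
\begin{equation}
\label{dimV}
\dim V = h^2/2+2 = 4k .
\end{equation}

For a meromorphic function $\varphi$, let $\varphi^*$ be the meromorphic function $\overline{\varphi \circ \tau}$. On $X_\R$ it coincides with $\bar\varphi$. The antilinear operation $*$ preserves $V$ and takes $W$ to $H^0(X,\bar A)$. Therefore
\begin{equation}
\label{prod}
g_1 g_2^* \in V \quad \mbox{for all } g_1, g_2 \in W .
\end{equation}

\section{Intersections of conjugate curves}
\label{inters}

For a non-zero $g \in W$, let $C_g = \mathrm{div}(g) + C_0$ be its zero divisor as a section of $A$. The section $g^*$ of $\bar A$ has the divisor $\tau C_g$. These two curves are irreducible and have different classes. Hence their intersection is a finite subscheme of length $a \cdot b = 2k$, which we denote by $\Gamma_g$.

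\subsection{The only relation on $\Gamma_g$}
The space $H^0(\Gamma_g, H)$ is the direct sum of local summands, one for each point of $\Gamma_g$. The next lemma is a form of the Cayley--Bacharach theorem.

\begin{lemma}
\label{CB}
Suppose that a linear function $\ell : H^0(\Gamma_g,H) \to \C$ vanishes on the restrictions of all elements of $V$, and also on the local summand at some point of $\Gamma_g$. Then $\ell=0$.
\end{lemma}

\noindent
{\it Proof.} Let ${\mathcal I}$ be the ideal sheaf of $\Gamma_g$. The Koszul complex of the pair $(g,g^*)$ gives an exact sequence
$$0 \to \OO_X \to A \oplus \bar A \to {\mathcal I} \otimes H \to 0 .$$
By Lemma \ref{irr}, $H^1(X,{\mathcal I} \otimes H)$ embeds in $H^2(X,\OO_X) \simeq \C$. The cokernel of the restriction map $V \to H^0(\Gamma_g,H)$ embeds in $H^1(X,{\mathcal I} \otimes H)$. So, up to a factor, at most one non-zero linear function vanishes on the image of $V$.

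Such a function is given by the sum of Grothendieck residues with respect to the pair of divisors $(C_g, \tau C_g)$:
$$\ell_0(\varphi) = \sum_{p \in \Gamma_g} \mathrm{Res}_p \frac{\varphi_p\, \Omega}{g g^*} \ ,$$
where $\varphi_p$ is a local section of $H$ representing $\varphi$ at $p$. We use three properties of residues, see Chapter 5 of \cite{GH}. First, the residue at $p$ does not depend on the choice of the representative. Second, by the global residue theorem, the sum is zero if $\varphi \in V$. Third, if $s$ and $t$ are local equations of the two curves at $p$, then the residue of $ds \wedge dt/(st)$ is their local intersection number, which is positive. Since $\Omega$ has no zeros, the last form can be written as $\varphi_p \Omega/(gg^*)$. Thus $\ell_0$ is non-zero on every local summand. The function $\ell$ is proportional to $\ell_0$ and vanishes on one summand, so $\ell=0$. \hfill $\Box_{\ref{CB}}$

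\subsection{Choice of the disc}
We use the following special case of Mumford's theorem \cite{Mu}. Let $\Omega$ be a holomorphic $2$-form on a smooth complex projective surface $X$, and let $\psi_1, \dots, \psi_n$ be morphisms from a smooth variety $Y$ to $X$. If the zero-cycles $\psi_1(y) + \dots + \psi_n(y)$, $y \in Y$, are all rationally equivalent, then $\sum \psi_i^*\Omega=0$.

\begin{lemma}
\label{disc}
There is a point $p_0 \in X_\R \setminus (C_0 \cup \tau C_0)$ with a neighborhood in $X$ that does not contain the whole of $\Gamma_g$ for any non-zero $g \in W$.
\end{lemma}

\noindent
{\it Proof.} Let $E$ be the set of all $p \in X$ such that $p$ is the only common point of some curve of class $a$ and some curve of class $b$. These curves are parameterized by two projective spaces, so $E$ is constructible by Chevalley's theorem. For $p \in E$, the cycle $2k \cdot p$ is the intersection cycle of two such curves. Hence all these cycles are rationally equivalent. If $E$ were Zariski dense, it would contain a non-empty Zariski open set $Y$. Mumford's theorem, applied to $2k$ copies of the inclusion $Y \to X$, would then give $2k\,\Omega=0$ on $Y$, which is false. So $E$ lies in a proper algebraic subset, and we can choose $p_0 \in X_\R$ outside $E \cup C_0 \cup \tau C_0$.

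Suppose that every neighborhood of $p_0$ contains some $\Gamma_g$. Then there is a sequence of unit vectors $g_n \in W$ such that the sets $\Gamma_{g_n}$ shrink to $p_0$, and we can assume that $g_n \to g \neq 0$. Since $p_0 \notin E$, the scheme $\Gamma_g$ has a point $p \neq p_0$. It is an isolated zero of the holomorphic section $(g,g^*)$ of $A \oplus \bar A$, so its local degree is positive. Therefore the sections $(g_n,g_n^*)$, which converge to $(g,g^*)$, have zeros converging to $p$. This contradicts the choice of $g_n$. \hfill $\Box_{\ref{disc}}$

\section{Proof of Theorem \ref{detect}}
\label{final}

\subsection{The space $\LL$}
Take holomorphic coordinates centered at $p_0$ in which $\tau$ is the complex conjugation. After rescaling them, we can identify $D$ with a coordinate disc in $X_\R$ that lies in the neighborhood from Lemma \ref{disc} and does not meet $C_0 \cup \tau C_0$. All functions from $W$ and $V$ are holomorphic near $D$ and are determined by their restrictions to $D$. Let $\LL$ be the space of restrictions to $D$ of the functions $\varphi \in V$ with $\varphi^*=\varphi$. It consists of real functions and contains the constants. Its complexification is the restriction of $V$, so $\dim \LL = 4k$ by (\ref{dimV}).

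Let $\lambda$ be a functional of index $\leq k$ that vanishes on $\LL$, and hence on $V$. We have to show that $\lambda=0$.

\subsection{Localization of $\lambda$}
The first step is a standard argument on indefinite Hermitian forms.

\begin{lemma}
\label{rad}
There is a non-zero $g \in W$ such that $\lambda$ vanishes on the ideal of $C^{2k}(D,\C)$ generated by $g$ and $\bar g$.
\end{lemma}

\noindent
{\it Proof.} By (\ref{prod}), the form $B_\lambda$ is identically zero on $W \times W$. Let $g_0, \dots, g_k$ be a basis of $W$. Suppose that the antilinear functions $B_\lambda(g_i, \cdot)$ on $C^{2k}(D,\C)$ are linearly independent. Then there are $v_0, \dots, v_k$ with $B_\lambda(g_i,v_j)=\delta_{ij}$. For real $t$ we have
$$B_\lambda(v_i - t g_i, v_j - t g_j) = B_\lambda(v_i,v_j) - 2t\,\delta_{ij} .$$
This matrix of size $k+1$ is negative definite for large $t$, which contradicts the condition on the index. Hence there is a non-zero $g \in W$ with $\lambda(g \bar v)=0$ for all $v$. Since $\lambda$ is real, also $\lambda(\bar g v)=0$ for all $v$. \hfill $\Box_{\ref{rad}}$

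\subsection{End of the proof}
Let $g$ be given by Lemma \ref{rad}. On $D$ we have $g^* = \bar g$, so the zeros of $g$ in $D$ are exactly the points of $\Gamma_g \cap D$. Define a linear function $\ell$ on $H^0(\Gamma_g,H)$ as follows. For an element $\varphi$ of this space, choose a smooth function $u : D \to \C$ that coincides near each point of $\Gamma_g \cap D$ with a holomorphic representative of $\varphi$ at this point, and put $\ell(\varphi)=\lambda(u)$.

This number does not depend on the choices. Indeed, the difference of two such functions $u$ belongs locally to the ideal generated by $g$ and $\bar g$: near the points of $\Gamma_g$ by the definition of this scheme, and near the other points because $g \neq 0$ there. By a partition of unity it belongs to this ideal globally, and Lemma \ref{rad} applies.

If $\varphi$ is the restriction of an element of $V$, we can take this element for $u$, and so $\ell(\varphi)=0$. By Lemma \ref{disc}, the scheme $\Gamma_g$ has a point outside $D$. On the local summand at this point $\ell$ is also zero, since we can take $u=0$. By Lemma \ref{CB}, $\ell=0$.

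Finally, any polynomial in the coordinates on $D$ can serve as the function $u$ for the element $\varphi$ defined by its germs at the points of $\Gamma_g \cap D$. Thus $\lambda$ vanishes on all polynomials. They are dense in $C^{2k}(D,\R)$, so $\lambda=0$. \hfill $\Box_{\ref{detect}}$

\subsection{A remaining question}
If $k$ is not a power of two, the estimates of Theorem \ref{main} differ by $\alpha(k)-1$, and we do not determine $d(k,2)$ exactly.

\begin{problem} \rm
Is it true that $d(k,2) = 4k-\alpha(k)$ for all $k$? By the argument of \S~\ref{prmain}, this would imply that the left inequality in (\ref{CH}) is an equality for all odd $m$.
\end{problem}

\end{document}
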